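# The Chevalley–Weil formula in characteristic $p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a finite group $G$ act on a curve $X$ in characteristic $p$. We give a formula for the $G$-module structure of the holomorphic differentials, the de Rham cohomology and the integral crystalline cohomology of $X$, with no hypothesis on $G$ or on the ramification. It consists of an explicit global term and one local term for each branch point. For $p$-groups it proves a conjecture of Garnek. We also determine, for every $p$, exactly when the Hodge–de Rham sequence splits equivariantly.

## 1. Introduction

Throughout, $k$ is an algebraically closed field of characteristic $p>0$ and $W=W(k)$. Curves are smooth, projective and connected. A finite group $G$ acts faithfully on a curve $X$, and $Y=X/G$ has genus $g_Y$. We write $G_x$ for the stabilizer of $x\in X$ and $G_{x,j}$ for the lower ramification groups. The action is *weakly ramified* if $G_{x,2}=1$ for all $x$.

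### 1.1. The problem and previous results

A problem going back to Hecke asks for the $kG$-module structure of $H^0(X,\Omega_X)$. One also wants the $WG$-lattice $H^1_{\rm cris}(X/W)$, its reduction $H^1_{\rm dR}(X)$, and the extension

$$0\to H^0(X,\Omega_X)\to H^1_{\rm dR}(X)\to H^1(X,\mathcal O_X)\to 0. \tag{1}$$

The formula of Chevalley and Weil [CW, EL] gives the answer when $p\nmid |G|$. For wild ramification, the strongest general results known to us are the following.

* **Weak ramification.** Köck [Kö] treated $H^0(X,\Omega_X)$, extending work of Kani and Nakajima on tame covers.
* **Cyclic Sylow $p$-subgroups.** The genus and the ramification data determine $H^0(X,\Omega_X)$ (Bleher–Chinburg–Kontogeorgis [BCK]), $H^1_{\rm dR}$ (Garnek–Kontogeorgis [GK]) and $H^1_{\rm cris}$ (Garnek [G5]).
* **$p$-groups.** Garnek conjectured that Hodge and de Rham cohomology are direct sums of a global part, depending only on $Y$ and the stabilizers, and of local parts, depending only on the completed local rings [G2, §1]. He proved this when all stabilizers are normal and the function field contains a "magical element" [G2, G3], and asked about a crystalline version. For the Klein four group see also [BC].
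* **Splitting.** For $p>2$, if (1) splits equivariantly then the action is weakly ramified [G1]. The converse was known for cyclic Sylow subgroups, for ordinary curves [G1], and under the hypotheses of [G2].

### 1.2. The formula

We treat all these modules at once. A *filtered module* is a pair $\mathbf M=(M,N)$ of $WG$-modules without $p$-torsion such that $pM\subseteq N\subseteq M$. It is a *filtered lattice* if $M$ is finitely generated. Put
$$\mathrm{gr}^1\mathbf M=N/pM,\qquad \mathrm{gr}^0\mathbf M=M/N.$$
For a $WG$-lattice $M$, put $M\langle0\rangle=(M,pM)$ and $M\langle1\rangle=(M,M)$, and write $M^\vee$ for its dual.

Let $\mathbf H(X)$ be $H^1_{\rm cris}(X/W)$ together with the preimage of $H^0(X,\Omega_X)\subseteq H^1_{\rm dR}(X)$. For this filtered lattice, the sequence $0\to\mathrm{gr}^1\to M/pM\to \mathrm{gr}^0\to0$ is (1).

The Krull–Schmidt theorem holds for filtered lattices, lattices and finite-dimensional $kG$-modules. In each case, $[\,\cdot\,]$ denotes the class in the $\mathbb Q$-vector space with basis the indecomposable objects. Thus **the class of an object determines it up to isomorphism**.

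Choose a nonempty finite $G$-stable set $S\subset X$ containing all points with nontrivial stabilizer. Let $B\subseteq S$ be a set of orbit representatives. Write $G_x=P_x\rtimes C_x$, where $P_x=G_{x,1}$ and $C_x$ is cyclic of order $e_x$. Let $\theta_x:G_x\to W^\times$ be the Teichmüller lift of the character of $G_x$ on $\mathfrak m_x/\mathfrak m_x^2$, and put $\vartheta_x=\theta_x^{|P_x|}$.

**The global term.** Choose an exact sequence
$$0\to J\to R\to W[S]\xrightarrow{\ \deg\ }W\to0$$
with $R$ a finitely generated projective $WG$-module, and set

$$T=[J]-[R]+(g_Y-1)[WG]+\sum_{x\in B}\sum_{j=0}^{e_x-1}\Big(1-\frac j{e_x}\Big)\big[\operatorname{Ind}_{C_x}^G\vartheta_x^{\,j}\big]. \tag{2}$$

By Schanuel's lemma, $T$ does not depend on the chosen sequence.

**The local terms.** By Harbater, Katz and Gabber [Ha; Ka, Theorem 1.4.1], there is a $G_x$-curve $X_x$ with a fixed point $\infty$ such that:

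* $\widehat{\mathcal O}_{X_x,\infty}\cong\widehat{\mathcal O}_{X,x}$ equivariantly;
* $X_x/P_x\cong\mathbb P^1$, and $P_x$ acts freely on $X_x\setminus\{\infty\}$.

This *HKG curve* is constructed from the action of $G_x$ on $\widehat{\mathcal O}_{X,x}$ alone. It has $p$-rank $0$ by the Deuring–Shafarevich formula, and its genus is $\frac12\sum_{j\ge2}(|G_{x,j}|-1)$.

**Theorem A.** *For every finite group $G$ acting faithfully on a curve $X$,*
$$[\mathbf H(X)]=T\langle1\rangle+T^\vee\langle0\rangle+\sum_{x\in B}\big[\operatorname{Ind}_{G_x}^G\mathbf H(X_x)\big].$$
*In particular, with $\overline T=T\otimes_Wk$,*
$$\begin{aligned}
[H^0(X,\Omega)]&=\overline T+\sum_{x\in B}[\operatorname{Ind}_{G_x}^GH^0(X_x,\Omega)],\\
[H^1_{\rm dR}(X)]&=\overline T+\overline T^\vee+\sum_{x\in B}[\operatorname{Ind}_{G_x}^GH^1_{\rm dR}(X_x)],\\
[H^1_{\rm cris}(X/W)]&=T+T^\vee+\sum_{x\in B}[\operatorname{Ind}_{G_x}^GH^1_{\rm cris}(X_x/W)].
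\end{aligned}$$

If $p\nmid|G|$, the local terms vanish and (2) is the classical Chevalley–Weil formula. A version for equivariant vector bundles is Proposition 5.1.

### 1.3. Consequences

**Corollary 1** (Garnek's conjecture and its crystalline form). *If $G$ is a $p$-group, then $T$ is the class of a lattice, again denoted $T$, and*
$$\mathbf H(X)\cong T\langle1\rangle\oplus T^\vee\langle0\rangle\oplus\bigoplus_{x\in B}\operatorname{Ind}_{G_x}^G\mathbf H(X_x).$$

**Corollary 2.** *Let $G$ be arbitrary. Suppose that at each point either $P_x$ is cyclic or $G_{x,2}=1$. Then $H^0(X,\Omega)$, $H^1_{\rm dR}(X)$ and $H^1_{\rm cris}(X/W)$ are determined by $g_Y$, the groups $G_{x,j}$ and the characters $\theta_x$, for $x\in B$.*

**Corollary 3.** *Suppose the action is weakly ramified and lifts to a smooth projective curve $\mathcal X/W$. Then $[H^0(\mathcal X,\Omega_{\mathcal X/W})]=T$. In particular, (2) gives the integral representation of $\mathrm{SL}_2(\mathbb Z/N)$ on the cusp forms $S_2(\Gamma(N),W)$, for all $N\ge3$ and all $p\nmid N$, including $p=2,3$.*

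The next theorem settles the splitting problem of [G1]. When $G_x\ne1$, let $n_x$ be the largest $j$ with $G_{x,j}\neq1$.

**Theorem B.** *The following are equivalent.*

1. *The sequence (1) splits $G$-equivariantly.*
2. *$H^1_{\rm dR}(X)\cong H^0(X,\Omega_X)\oplus H^1(X,\mathcal O_X)$ as $kG$-modules.*
3. *At every $x\in X$, either $G_{x,2}=1$, or*
$$p=2,\qquad |G_{x,2}|=2,\qquad n_x\equiv1\pmod{|G_{x,1}|}.$$

*In particular, for odd $p$ the sequence splits if and only if the action is weakly ramified.*

The arXiv version of [G1] presents $y^2+y=x^3$ in characteristic $2$ as a weakly ramified non-split example. That action is non-split, but it is not weakly ramified: at the origin, $G_{x,1}=Q_8$ and $G_{x,2}=G_{x,3}=\{\pm1\}$, with $n_x=3$.

Theorem A reduces the problem to HKG curves. It does not classify the local terms, and our last result shows that they cannot be built from any finite list of modules. It answers a question of [G4, §1] for odd $p$.

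**Theorem C.** *Let $p$ be odd and let $G$ have non-cyclic Sylow $p$-subgroups. As $X$ runs over the $G$-curves, each of $H^0(X,\Omega)$, $H^1_{\rm dR}(X)$ and $H^1_{\rm cris}(X/W)$ has indecomposable direct summands of arbitrarily large rank.*

**Method.** Up to projective summands, the decomposition into global and local parts is the decomposition by Frobenius slopes. Slopes $0$ and $1$ give the global term; modulo $p$, this part goes back to Nakajima [Na] and Borne [Bo]. The remaining slopes are controlled by the Witt vectors of the maximal ideals $\mathfrak m_x$, which are the same for $X$ and for the curves $X_x$. The projective summands are then found from Brauer characters.

## 2. Two algebraic lemmas

Modules in this section need not be finitely generated. Fix a Sylow $p$-subgroup $P\subseteq G$. Call a $WG$-module $M$ *acyclic* if its Tate cohomology $\widehat H^*(P,M)$ vanishes. This depends only on the underlying $\mathbb ZG$-module. It implies $H^1(G,M)=0$, and it has the two-out-of-three property for short exact sequences.

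**Lemma 2.1.**

(a) *A $kG$-module is acyclic if and only if it is projective, if and only if it is injective.*

(b) *A $WG$-module $M$ without $p$-torsion is acyclic if and only if $M/pM$ is projective. A lattice is acyclic if and only if it is projective.*

(c) *Let $G$ act on a commutative $W$-algebra $A$ containing an element $w$ with $\sum_{g\in P}gw=1$. Then every $A$-module with a semilinear $G$-action is acyclic.*

*Proof.* (a) A $kP$-module with vanishing Tate cohomology is free [Br, VI.8.5]. A $kG$-module is projective if its restriction to $P$ is. Projective and injective $kG$-modules coincide.

(b) The module $M/pM$ is acyclic exactly when $p$ acts bijectively on $\widehat H^*(P,M)$, and this group is killed by $|P|$. A lattice is projective exactly when its reduction is.

(c) The identity of the module is the $P$-norm of multiplication by $w$, so it induces zero on Tate cohomology. ∎

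A morphism $(M,N)\to(M',N')$ is a $WG$-linear map $M\to M'$ carrying $N$ into $N'$. A sequence of filtered modules is *exact* if it is exact on both members of the pair. Call a filtered module *negligible* if $\mathrm{gr}^0$ and $\mathrm{gr}^1$ are projective $kG$-modules. Direct summands of negligible modules are negligible, and so are modules induced from negligible modules for subgroups.

**Lemma 2.2.**

(a) *A negligible filtered lattice has the form $R_0\langle0\rangle\oplus R_1\langle1\rangle$ with $R_0,R_1$ projective.*

(b) *An exact sequence $0\to\mathbf Q\to\mathbf E\to\mathbf M\to0$ splits if $\mathbf Q$ is negligible and $\mathbf M$ is a filtered lattice.*

(c) *Suppose $\mathbf M\oplus\mathbf Q'\cong\mathbf M'\oplus\mathbf Q$, where $\mathbf M,\mathbf M'$ are filtered lattices and $\mathbf Q,\mathbf Q'$ are negligible. Then every non-negligible indecomposable has the same multiplicity in $\mathbf M$ and in $\mathbf M'$.*

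*Proof.* (a) We have $M/pM\cong\mathrm{gr}^0\oplus\mathrm{gr}^1$, so $M$ is projective. Lift an equivariant idempotent of $M/pM$ with image $N/pM$ to an equivariant idempotent of $M$. Its kernel and image are $R_0$ and $R_1$.

(b) Write $M=M_0\oplus M_1$ as a $W$-module, with $N=pM_0\oplus M_1$. Lift a basis of $M_1$ to the second member of $\mathbf E$, and lift a basis of $M_0$ arbitrarily. This gives a $W$-linear section respecting the filtrations.

Such sections form a torsor under the $G$-module $\mathcal H$ of filtered $W$-linear maps $\mathbf M\to\mathbf Q$. There is an exact sequence
$$0\to\mathcal H\to\operatorname{Hom}_W(M,Q)\to\operatorname{Hom}_k(\mathrm{gr}^1\mathbf M,\mathrm{gr}^0\mathbf Q)\to0.$$
The modules $Q/pQ$ and $\mathrm{gr}^0\mathbf Q$ are projective, and remain so after tensoring with any $kG$-module. By Lemma 2.1 the last two terms are acyclic. Hence $H^1(G,\mathcal H)=0$, and some section is equivariant.

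(c) Let $\Lambda$ be a non-negligible indecomposable filtered lattice. Its endomorphism ring is a finite $W$-algebra with no nontrivial idempotents, so it is local with residue field $k$. For a filtered module $\mathbf Z$, let $\mu(\mathbf Z)$ be the rank of the composition pairing
$$\operatorname{Hom}(\Lambda,\mathbf Z)\times\operatorname{Hom}(\mathbf Z,\Lambda)\to\operatorname{End}(\Lambda)/\mathrm{rad}=k.$$
This rank is additive in $\mathbf Z$, and it is nonzero only if $\Lambda$ is a summand of $\mathbf Z$. So $\mu(\mathbf Q)=\mu(\mathbf Q')=0$. On filtered lattices, $\mu$ is the multiplicity of $\Lambda$. ∎

## 3. Theorem A up to projective summands

### 3.1. Slopes

We use the following standard facts, all functorial in $X$ ([Od] and [Il, II, §§2–3]). The lattice $H=H^1_{\rm cris}(X/W)$ has semilinear operators $F,V$ with $FV=VF=p$, and $\mathbf H(X)=(H,VH)$. There is a canonical decomposition
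$$H=H^{\rm et}\oplus H^{\rm ll}\oplus H^{\rm mult}.$$
Here $F$ is bijective on $H^{\rm et}$, $V$ is bijective on $H^{\rm mult}$, and both are topologically nilpotent on $H^{\rm ll}$. Poincaré duality gives $H^{\rm mult}\cong (H^{\rm et})^\vee$, and the rank of these two lattices is the $p$-rank of $X$. Finally,
$$H/H^{\rm mult}\cong H^1(X,W\mathcal O):=\varprojlim H^1(X,W_n\mathcal O),$$
compatibly with $F$ and $V$. In particular,

$$\mathbf H(X)=H^{\rm et}\langle0\rangle\oplus(H^{\rm ll},VH^{\rm ll})\oplus H^{\rm mult}\langle1\rangle. \tag{3}$$

More generally, any $WG$-module $M$ without $p$-torsion that has such equivariant operators $F,V$ gives a filtered module $(M,VM)$. Since $V$ is injective on such modules, this construction preserves short exact sequences.

### 3.2. A presentation by Witt vectors

Let $\Sigma\subset X$ be a nonempty finite $G$-stable set containing every $x$ with $P_x\ne1$. Let $A$ be the coordinate ring of the affine curve $U=X\setminus\Sigma$. Let $\mathcal O_x$, $\mathfrak m_x$ and $L_x$ denote the completed local ring at $x$, its maximal ideal and its fraction field. A subscript $\Sigma$ denotes the product over $x\in\Sigma$. Define
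$$D=W(\mathfrak m_\Sigma),\qquad Q=W(L_\Sigma)/W(A),\qquad M=W(L_\Sigma)/\big(W(A)+D\big),$$
where $W(\mathfrak m_\Sigma)$ consists of the Witt vectors with all components in $\mathfrak m_\Sigma$.

**Proposition 3.1.** *There are exact sequences of $WG$-modules without $p$-torsion, compatible with $F$ and $V$,*

$$0\to W[\Sigma]/W\to M\to H^1(X,W\mathcal O)\to0, \tag{4}$$

$$0\to D\to Q\to M\to0. \tag{5}$$

*The filtered module $(Q,VQ)$ is negligible.*

*Proof.* Let $j:U\to X$ be the inclusion. The sequence of sheaves
$$0\to W_n\mathcal O_X\to j_*W_n\mathcal O_U\to\bigoplus_{x\in\Sigma}W_n(L_x)/W_n(\mathcal O_x)\to0$$
is exact, and its middle term has no $H^1$. Both statements are clear for $n=1$ and follow in general from the $V$-filtration. We obtain exact sequences
$$0\to W_n(k)\to W_n(A)\oplus W_n(\mathcal O_\Sigma)\to W_n(L_\Sigma)\to H^1(X,W_n\mathcal O)\to0.$$
The first three terms have surjective transition maps, so the inverse limit is exact. Since $W(\mathcal O_\Sigma)=W[\Sigma]\oplus D$ and $W(A)\cap D=0$, we get (4) and (5).

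By (4), $M$ is a lattice. The module $D$ has no $p$-torsion because $\mathcal O_\Sigma$ is reduced. By (5), $Q$ has none either.

The group $P$ acts freely on $U$, so $A/A^P$ is a Galois étale extension and some $a\in A$ has $P$-trace $1$. The trace of the Teichmüller lift $[a]$ has first component $1$, so it is a $P$-invariant unit of $W(A)$. Dividing $[a]$ by this unit gives an element of trace $1$. By Lemma 2.1(c), the $W(A)$-module $Q$ is acyclic.

As $\mathbb ZG$-modules, $VQ$ and $pQ$ are isomorphic to $Q$. Hence $Q/VQ$ and $VQ/pQ$ are acyclic, and so they are projective $kG$-modules. ∎

### 3.3. Comparison with the HKG curves

Apply Proposition 3.1 to $X$ with $\Sigma=S$, and keep the notation $D,Q,M$. Note that
$$D=\bigoplus_{x\in B}\operatorname{Ind}_{G_x}^GW(\mathfrak m_x).$$

Apply the proposition also to each $G_x$-curve $X_x$, with $\Sigma=\{\infty\}$. In this case the first term of (4) vanishes. Moreover $H^1(X_x,W\mathcal O)=H^1_{\rm cris}(X_x/W)$, since $X_x$ has $p$-rank $0$. Inducing (5) to $G$ and summing over $x\in B$ gives

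$$0\to D\to Q'\to M'\to0,\qquad M'=\bigoplus_{x\in B}\operatorname{Ind}_{G_x}^GH^1_{\rm cris}(X_x/W). \tag{6}$$

Here $(Q',VQ')$ is negligible and $F$ is topologically nilpotent on $M'$. The module $D$ is the same in (5) and (6).

Let $E$ be the pushout of $Q\leftarrow D\to Q'$. It fits into exact sequences
$$0\to Q'\to E\to M\to0,\qquad 0\to Q\to E\to M'\to0,$$
compatible with $F$ and $V$. By Lemma 2.2(b), both split as sequences of filtered modules. Write $\equiv$ for equality modulo rational combinations of negligible filtered lattices. Lemma 2.2(c) gives

$$[(M,VM)]\equiv\sum_{x\in B}[\operatorname{Ind}_{G_x}^G\mathbf H(X_x)]. \tag{7}$$

Now take the Fitting decomposition $M=M^{\rm et}\oplus M^{\rm nil}$, with $F$ bijective on the first summand and topologically nilpotent on the second. It is stable under $G$ and $V$. By (4), we have $M^{\rm nil}\cong H^{\rm ll}$, and there is an exact sequence

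$$0\to W[S]/W\to M^{\rm et}\to H^{\rm et}\to0. \tag{8}$$

We claim that $M^{\rm et}$ is projective. Since $Q$ and $Q'$ are acyclic, (5) and (6) give isomorphisms
$$\widehat H^i(P,M)\cong\widehat H^{i+1}(P,D)\cong\widehat H^i(P,M')$$
commuting with $F$. On $M'$, a high power of $F$ is $|P|$ times an equivariant additive endomorphism. So $F$ is nilpotent on these groups. It is also bijective on the direct summand $\widehat H^i(P,M^{\rm et})$, which must therefore vanish. The claim follows from Lemma 2.1(b).

Thus $(M^{\rm et},VM^{\rm et})=M^{\rm et}\langle0\rangle$ is negligible, and (7) holds with $H^{\rm ll}$ in place of $M$. Dualizing (8) gives an exact sequence
$$0\to H^{\rm mult}\to(M^{\rm et})^\vee\to W[S]\to W\to0.$$
By Schanuel's lemma, $[H^{\rm mult}]$ differs from $[J]$ by projective classes. The same is true of $T$. Dually, $[H^{\rm et}]$ differs from $T^\vee$ by projective classes.

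Combining this with (3) and Lemma 2.2(a), we obtain

$$[\mathbf H(X)]-T\langle1\rangle-T^\vee\langle0\rangle-\sum_{x\in B}[\operatorname{Ind}_{G_x}^G\mathbf H(X_x)]=\pi_0\langle0\rangle+\pi_1\langle1\rangle, \tag{9}$$

where $\pi_0,\pi_1$ are rational combinations of classes of projective lattices.

## 4. The projective summands

It remains to show that $\pi_0=\pi_1=0$. By Serre duality, $\mathrm{gr}^0$ of the left side of (9) is dual to its $\mathrm{gr}^1$, so $\pi_0=\pi_1^\vee$. The Brauer characters of the indecomposable projectives are linearly independent. It therefore suffices to show that $\mathrm{gr}^1$ of the left side of (9) has Brauer character zero.

Write $\chi$ for Brauer characters, and let $d_x$ be the exponent of the different at $x$. Define a class function on the $p$-regular elements of $G_x$ by
$$\varphi_x(1)=1+\frac{d_x}2,\qquad \varphi_x(g)=\frac1{1-\theta_x(g)}\quad(g\ne1).$$
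Then

$$\chi(H^0(X,\Omega))=1-\chi(k[S])+(g_Y-1)\chi(kG)+\sum_{x\in B}\operatorname{Ind}_{G_x}^G\varphi_x. \tag{10}$$

Indeed, at $g=1$ this is the Riemann–Hurwitz formula. At a $p$-regular element $g\neq1$ it is the Eichler trace formula
$$\chi(H^0(X,\Omega))(g)=1+\sum_{gx=x}\frac{\theta_x(g)}{1-\theta_x(g)},$$
that is, the classical Chevalley–Weil formula for the group $\langle g\rangle$ of order prime to $p$ [EL].

We now apply (10) to $X_x$. The group $C_x$ acts on $X_x/P_x\cong\mathbb P^1$ with cotangent character $\vartheta_x$ at $\infty$. It has another fixed point, say $0$, with cotangent character $\vartheta_x^{-1}$. Take for $S$ the union of $\{\infty\}$ and the fibre of $X_x$ over $0$. This fibre is the $G_x$-set $G_x/C_x$, and the corresponding function $\varphi_0$ on $C_x$ is
$$\varphi_0(1)=\frac{e_x+1}2,\qquad\varphi_0(g)=\frac1{1-\vartheta_x(g)^{-1}}\quad(g\neq1).$$
So (10) for $X_x$ reads
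$$\varphi_x=\chi(H^0(X_x,\Omega))+\operatorname{Ind}_{C_x}^{G_x}\rho_x,\qquad \rho_x=1+\chi(kC_x)-\varphi_0.$$
We have $\rho_x(1)=(e_x+1)/2$ and $\rho_x(g)=1/(1-\vartheta_x(g))$ for $g\ne1$. These are the values of $\sum_{j=0}^{e_x-1}(1-j/e_x)\vartheta_x^j$.

Substitute this into (10) for $X$. Since $[J]-[R]$ has Brauer character $1-\chi(k[S])$, we get
$$\chi(H^0(X,\Omega))=\chi(\overline T)+\sum_{x\in B}\chi\big(\operatorname{Ind}_{G_x}^GH^0(X_x,\Omega)\big).$$
This proves Theorem A. ∎

## 5. The corollaries, and vector bundles

**Proof of Corollary 1.** The coefficients of the non-projective indecomposables in $T$ are their multiplicities in $J$. The only indecomposable projective is $WG$. Since $X_x/G_x\cong\mathbb P^1$, the lattice $\operatorname{Ind}_{G_x}^GH^1_{\rm cris}(X_x/W)$ has no nonzero invariants, and hence no projective summand.

By Theorem A, the coefficient of $[WG]$ in $T$ is therefore the multiplicity of $WG\langle1\rangle$ in $\mathbf H(X)$. So all coefficients of $T$ are nonnegative integers, and Krull–Schmidt gives the isomorphism. ∎

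To compare with [G3], suppose that the stabilizers generate the $p$-group $G$. Then the $G_x$ with $x\in B$ already generate $G$, as one sees modulo the Frattini subgroup. So the map of augmentation ideals $\bigoplus_{x\in B}\operatorname{Ind}_{G_x}^GI_{G_x}\to I_G$ is surjective. Let $I_{X/Y}$ be its kernel. By the snake lemma we may take $J=I_{X/Y}$ and $R=WG^{|B|-1}$. This gives $T=WG^{g_Y}\oplus I_{X/Y}$, whose reduction is the global term of [G3].

**Proof of Corollary 2.** The class $T$ depends only on the stated data. If $G_{x,2}=1$, then $X_x$ has genus $0$. If $P_x$ is cyclic, apply the theorems of [BCK], [GK] and [G5] quoted in §1.1 to the $G_x$-curve $X_x$. Its genus and ramification data are determined by the ramification data at $x$, as in §4. ∎

**Proof of Corollary 3.** All the $X_x$ have genus $0$. By Theorem A, $T$ is the class of a lattice and $\mathbf H(X)\cong T\langle1\rangle\oplus T^\vee\langle0\rangle$. The composite
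$$H^0(\mathcal X,\Omega_{\mathcal X/W})\to H^1_{\rm dR}(\mathcal X/W)=H^1_{\rm cris}(X/W)\to T$$
is an isomorphism modulo $p$, hence an isomorphism.

The modular curve $X(N)$ has good reduction at $p\nmid N$, with a faithful action of $\mathrm{SL}_2(\mathbb Z/N)/\{\pm1\}$. The action is tame except over $j=0$ when $p=2$ or $3$, where the stabilizers are $A_4$ and $S_3$ respectively [Ig]. Comparing the Riemann–Hurwitz formulas of the two fibres gives $d_x/|G_x|=\frac12+\frac23$ at these points. So $d_x=11+3$ for $p=2$ and $d_x=5+2$ for $p=3$. In both cases $G_{x,2}=1$. ∎

The same method applies, more simply, to Riemann–Roch spaces and polydifferentials. For cyclic Sylow subgroups these were studied in [BW].

Let $\mathcal E$ be a $G$-equivariant vector bundle on $X$, with completed stalks $\mathcal E_x$. By Hilbert 90 and the normal basis theorem, $\mathcal E_x\otimes L_x$ is free over $L_x^{G_x}[G_x]$. Choose a basis lying in $\mathcal E_x$, and let $\mathcal F_x$ be its $\mathcal O_x^{G_x}[G_x]$-span. Then $\mathcal E_x/\mathcal F_x$ is a finite-dimensional $kG_x$-module.

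**Proposition 5.1.** *If $H^1(X,\mathcal E)=0$, then $H^0(X,\mathcal E)$ and $\bigoplus_{x\in B}\operatorname{Ind}_{G_x}^G(\mathcal E_x/\mathcal F_x)$ have the same non-projective indecomposable summands, with multiplicities.*

The projective summands are then determined by the Brauer character, which is given by [Kö, Theorem 3.1].

*Proof.* Put $U=X\setminus S$ and consider the exact sequence
$$0\to H^0(X,\mathcal E)\to\mathcal E(U)\oplus\bigoplus_{x\in S}\mathcal E_x\to\bigoplus_{x\in S}\mathcal E_x\otimes L_x\to0.$$
By Lemma 2.1, $\mathcal E(U)$ and the last term are projective $kG$-modules. In particular the sequence splits. Each $\mathcal F_x$ is a free, hence injective, $kG_x$-module, so $\mathcal E_x\cong\mathcal F_x\oplus\mathcal E_x/\mathcal F_x$. Cancel the projective summands as in the proof of Lemma 2.2(c). ∎

## 6. Proof of Theorem B

Clearly condition 1 implies condition 2. Conversely, if condition 2 holds, a dimension count shows that $\operatorname{Hom}_{kG}(H^1(X,\mathcal O),-)$ takes the sequence (1) to a short exact sequence. So the identity of $H^1(X,\mathcal O)$ lifts, and the sequence splits.

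We will use the usual Čech description of de Rham cohomology. Fix $x\in X$, put $U=X\setminus\{x\}$, and let
$$Z=\{(\omega,h)\in\Omega(U)\times L_x/\mathcal O_x:\ \omega-dh\text{ is regular at }x\}.$$
Then, as $G_x$-modules,

$$H^1_{\rm dR}(X)=Z/\{(df,f):f\in\mathcal O(U)\}, \tag{11}$$

and a holomorphic form $\omega$ has class $(\omega,0)$. The projection $Z\to L_x/\mathcal O_x$ is surjective, because $dh$ has residue zero.

### Splitting implies condition 3

Let $r:H^1_{\rm dR}(X)\to H^0(X,\Omega)$ be an equivariant retraction. For $h\in L_x/\mathcal O_x$, choose $(\omega,h)\in Z$ and put
$$\omega_h=\omega-r(\omega,h).$$
This form does not depend on the choice of $\omega$, so the map $h\mapsto\omega_h$ is $G_x$-equivariant. The form $\omega_h$ has the same polar part at $x$ as $dh$.

Let $t$ be a uniformizer at $x$, and let $1\le i\le j$ with $p\nmid i$. The class of $t^{-i}$ in $L_x/\mathcal O_x$ is fixed by $G_{x,j}$. So $\omega_{t^{-i}}$ is a $G_{x,j}$-invariant rational form of order $-i-1$ at $x$. An invariant form is pulled back from $X/G_{x,j}$. Therefore

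$$-i-1\equiv\delta_j\pmod{|G_{x,j}|}, \tag{12}$$

where $\delta_j$ is the exponent of the different of $X\to X/G_{x,j}$ at $x$.

If $p$ is odd, take $j=2$ and $i=1,2$. Subtracting the two congruences gives $G_{x,2}=1$.

Let $p=2$. The positive lower ramification jumps are congruent modulo $p$ [Se, IV, Proposition 11]. The last one is the jump of an Artin–Schreier extension, so all of them are odd. Hence $G_{x,2}=G_{x,3}$. Taking $j=3$ and $i=1,3$ in (12) gives $|G_{x,2}|\le2$.

If $|G_{x,2}|=2$, then $\delta_1=2(|P_x|-1)+(n_x-1)$. Taking $i=j=1$ in (12) gives $n_x\equiv1\pmod{|P_x|}$.

### Condition 3 implies splitting

By Theorem A, each indecomposable summand of $\mathbf H(X)$ either has the form $M\langle0\rangle$ or $M\langle1\rangle$, or is a summand of some $\operatorname{Ind}_{G_x}^G\mathbf H(X_x)$. So it suffices to split the sequence (1) for each $X_x$. By averaging over $C_x$, it suffices to split it $P_x$-equivariantly.

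If $G_{x,2}=1$, then $X_x$ has genus $0$ and there is nothing to prove.

Otherwise $p=2$, $G_{x,2}=\langle\iota\rangle$ has order $2$, and $n_x=1+a|P_x|$ for some integer $a$. The genus of $X_x$ is $(n_x-1)/2$, and Riemann–Hurwitz shows that $X_x/\langle\iota\rangle$ has genus $0$. Thus $\iota$ acts as $-1$ on the Jacobian, and so trivially on $H^1_{\rm dR}(X_x)$. The sequence (1) for $X_x$ is therefore a sequence of $k\Gamma$-modules, where $\Gamma=P_x/\langle\iota\rangle$.

Let $u$ be an affine coordinate on $X_x/P_x$ with its pole at $\infty$. The $P_x$-invariant holomorphic forms are the forms $f(u)\,du$ with $f$ a polynomial satisfying
$$|P_x|(\deg f+2)\le\delta_1=(a+2)|P_x|-2.$$
They form a space of dimension $a$. Since $\Gamma$ is a $2$-group, the injective hull of $H^0(X_x,\Omega)$ is $(k\Gamma)^a$. But
$$\dim H^0(X_x,\Omega)=(n_x-1)/2=a|\Gamma|.$$
So $H^0(X_x,\Omega)$ is an injective $k\Gamma$-module, and the sequence splits. ∎

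## 7. Proof of Theorem C

Since $p$ is odd, $G$ contains a subgroup $\Gamma\cong(\mathbb Z/p)^2$. Let $\chi_1,\chi_2:\Gamma\to\mathbb F_p$ be the two coordinates, and put $\xi_i=\sum_{g\in\Gamma}\chi_i(g)g$. For a $k\Gamma$-module $M$, define the $k[\lambda]$-module
$$C(M)=\operatorname{coker}\big(\xi_1-\lambda\xi_2:M[\lambda]\to M[\lambda]\big).$$
This construction is additive in $M$. By the Smith normal form, the torsion of $C(M)$ has dimension at most $\dim M$. Hence, if $M$ is a finite-dimensional $kG$-module and $C(M)$ contains a copy of $k[\lambda]/(\lambda-\lambda_0)^n$, then $M$ has an indecomposable summand of dimension at least $n$.

We produce such submodules with $n$ arbitrarily large. The statement for $H^1_{\rm cris}$ follows from that for $H^1_{\rm dR}$ by reduction modulo $p$.

### 7.1. A family of HKG curves

We deform the family of [G4] by letting its parameter be a nonconstant function. Fix $c\in k\setminus\mathbb F_p$ and an integer $m>p$ prime to $p$. Put $s=1/u$ and $\beta=c+s$. Let $X'$ be the $\Gamma$-cover of the $u$-line given by
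$$y_1^p-y_1=\beta^ps^{-m},\qquad y_2^p-y_2=s^{-m},\qquad gy_i=y_i+\chi_i(g).$$
It is étale over the affine line and totally ramified at $\infty$, so it is an HKG curve.

Write $A=\mathcal O(X'\setminus\{\infty\})$, $K=k((s))$, $\mathfrak o=k[[s]]$ and $\mathfrak n=s\mathfrak o$. Let $L/K$ be the local extension at $\infty$, with valuation normalized by $v(s)=1$, and let $\mathrm{tr}$ denote the trace for $\Gamma$. Put
$$z=y_1-\beta y_2,\qquad a=\lfloor m/p^2\rfloor,\qquad b=\lfloor m/p\rfloor.$$
We have $z^p-z=(\beta-\beta^p)y_2$, and $\beta-\beta^p$ is a unit of $\mathfrak o$. So $v(y_2)=-m/p$ and $v(z)=-m/p^2$. The valuations of $1,z,y_2$ are distinct modulo $\mathbb Z$. Hence, for $h_0,h_1,h_2\in K$,

$$h_0+h_1z+h_2y_2\in\mathcal O_L\iff h_0\in\mathfrak o,\ h_1\in\mathfrak n^{a+1},\ h_2\in\mathfrak n^{b+1}. \tag{13}$$

**Lemma 7.1.** *If $f\in A$ and $f\equiv h_1z+h_2y_2\pmod{\mathcal O_L}$ with $h_1,h_2\in\mathfrak n$, then $f$ is constant.*

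*Proof.* For $g\in\Gamma$ we have $(g-1)f\in A\cap\mathcal O_L=k$. Hence $f=f_0+c_1y_1+c_2y_2$ with $f_0\in k[u]$ and $c_1,c_2\in k$. Then
$$f_0+(c_1-h_1)z+(c_1\beta+c_2-h_2)y_2\in\mathcal O_L.$$
By (13), $c_1=0$, $c_2=0$ and $f_0\in k$. ∎

Identify differentials of $K$ with elements of $K$ using the basis $ds/s$. This identifies the polynomial forms $k[u]\,du$ with $K/\mathfrak o$. For a form $\eta$ regular at $\infty$, put
$$\eta_1=\mathrm{tr}(z\eta),\qquad\eta_2=\mathrm{tr}(y_2\eta)\qquad\text{in }K/\mathfrak o.$$
For $h_1,h_2\in\mathfrak n$ we have
$$\operatorname{Res}(h_1\eta_1+h_2\eta_2)=\operatorname{Res}\big((h_1z+h_2y_2)\eta\big).$$
By (13), it follows that

$$(\eta_1,\eta_2)\in\mathfrak n^{-a}/\mathfrak o\times\mathfrak n^{-b}/\mathfrak o. \tag{14}$$

Every pair in (14) comes from a global holomorphic form. Indeed, the transpose of the map $\eta\mapsto(\eta_1,\eta_2)$ under Serre duality is
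$$\mathfrak n/\mathfrak n^{a+1}\times\mathfrak n/\mathfrak n^{b+1}\to H^1(X',\mathcal O)=L/(A+\mathcal O_L),\qquad(h_1,h_2)\mapsto h_1z+h_2y_2,$$
and this is injective by Lemma 7.1 and (13).

Finally, for any function or form $w$,

$$\xi_iw=\mathrm{tr}(y_iw)-y_i\,\mathrm{tr}(w). \tag{15}$$

### 7.2. Holomorphic differentials

A holomorphic form $\eta$ has trace zero. By (15), $\xi_2\eta$ and $\xi_1\eta$ are the polynomial forms $\eta_2$ and $\eta_1+\beta\eta_2$. Since every pair in (14) occurs, $C(H^0(X',\Omega))$ contains
$$(\mathfrak n^{-b}/\mathfrak n^{-a})[\lambda]/(\beta-\lambda)\cong k[\lambda]/(\lambda-c)^{b-a}.$$
The exponent $b-a$ tends to infinity with $m$.

### 7.3. De Rham cohomology

Let $M=H^1_{\rm dR}(X')$. By (11), a class is represented by a pair $(\omega,h)$ with $h\in L$ and $\eta=\omega-dh$ regular at $\infty$. Since $\mathrm{tr}A=k[u]$, we may arrange that $h_0=\mathrm{tr}\,h$ lies in $\mathfrak n$. Then $\mathrm{tr}\,\omega=dh_0+\mathrm{tr}\,\eta$ is regular on all of $\mathbb P^1$, so it is zero.

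Every $h_0\in\mathfrak n$ occurs in this way. By adding holomorphic forms to $\omega$, we can prescribe $(\eta_1,\eta_2)$ in (14) independently of $h_0$.

Apply (15) and subtract $(df,f)$, where $f\in k[u]$ is the polar part of $\mathrm{tr}(y_ih)$. We find that $\xi_i(\omega,h)$ is represented by $(\omega_i,-h_0y_i)$, where $\omega_i$ is the polynomial form with class
$$\mathrm{tr}(y_i\omega)-d\,\mathrm{tr}(y_ih)=\mathrm{tr}(y_i\eta)-h_0\,dy_i\qquad\text{in }K/\mathfrak o.$$
In our basis, $dy_2=ms^{-m}$ and $dy_1=m\beta^ps^{-m}$.

Let $E\subseteq M$ be the subspace of classes $(\omega',h_1z+h_2y_2)$ with $\omega'$ a polynomial form and $h_1,h_2\in\mathfrak n$. By Lemma 7.1 and (13), the coordinates $(\omega',h_1,h_2)$ define an embedding
$$E\hookrightarrow E'=K/\mathfrak o\oplus\mathfrak n/\mathfrak n^{a+1}\oplus\mathfrak n/\mathfrak n^{b+1}.$$
The image $I$ of $\xi_1-\lambda\xi_2$ lies in $E[\lambda]$. It consists of the triples
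$$\Big(\eta_1+(\beta-\lambda)\eta_2-m(\beta^p-\lambda)s^{-m}h_0,\ \ -h_0,\ \ -(\beta-\lambda)h_0\Big),$$
where $h_0,\eta_1,\eta_2$ are now polynomials in $\lambda$. Both $M[\lambda]/E[\lambda]$ and $E'[\lambda]/E[\lambda]$ are free over $k[\lambda]$. Hence $C(M)$ and $E'[\lambda]/I$ have the same torsion submodule.

The last two coordinates of such a triple vanish exactly when $h_0\in\mathfrak n^{b+1}[\lambda]$. Since $p$ is odd, $m\ge2b+1$, so $\mathfrak n^{-b}\subseteq\mathfrak n^{b+1-m}$. Using that $\beta-\beta^p$ is a unit, we get
$$I\cap(K/\mathfrak o)[\lambda]=\Big(\mathfrak n^{-b}[\lambda]+(\beta^p-\lambda)\,\mathfrak n^{b+1-m}[\lambda]\Big)\Big/\mathfrak o[\lambda].$$
Therefore $C(M)$ contains
$$(\mathfrak n^{b+1-m}/\mathfrak n^{-b})[\lambda]/(\beta^p-\lambda)\cong k[s]/(s^{m-2b-1}),$$
on which $\lambda$ acts as $c^p+s^p$. The element $1$ generates a copy of $k[\lambda]/(\lambda-c^p)^n$ with $n=\lceil(m-2b-1)/p\rceil$. This exponent tends to infinity with $m$.

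### 7.4. Passing to $G$

Let $N=|G|$ and embed $G$ in the symmetric group $\mathfrak S_N$ by left multiplication. By weak approximation and Krasner's lemma, there is a separable polynomial of degree $N$ over $k(u)$ with the following local behaviour:

* at $\infty$ it defines the étale algebra $L^{[G:\Gamma]}$;
* at three other places its local Galois groups are generated by an $N$-cycle, an $(N-1)$-cycle and a transposition.

Here we use that $k((s))$ has cyclic extensions of every degree. The Galois group of this polynomial is doubly transitive and contains a transposition, so it is $\mathfrak S_N$.

Its splitting field defines an $\mathfrak S_N$-curve $X$. With a suitable labelling of the roots, $X$ has a point with stabilizer $\Gamma$ whose completed local field is equivariantly isomorphic to $L$. Restrict the action to $G$.

By Corollary 1 applied to $\Gamma$, the filtered lattice $\mathbf H(X')$ is a direct summand of $\mathbf H(X)|_\Gamma$. So $C(H^0(X,\Omega))$ and $C(H^1_{\rm dR}(X))$ contain the submodules found in §7.2 and §7.3. Letting $m\to\infty$ proves Theorem C. ∎
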